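\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,a4wide}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OO}{\mathbb{O}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\AC}{\mathcal{A}}
\newcommand{\DC}{\mathcal{D}}
\newcommand{\KC}{\mathcal{K}}
\newcommand{\LC}{\mathcal{L}}
\newcommand{\TC}{\mathcal{T}}
\newcommand{\UC}{\mathcal{U}}
\newcommand{\VC}{\mathcal{V}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\la}{\lambda}
\newcommand{\oK}{\overline{K}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\HOM}{\mathrm{HOM}}
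\newcommand{\END}{\mathrm{END}}
\newcommand{\HMF}{\mathrm{HMF}}
\newcommand{\sym}{\mathrm{Sym}}

\title{A categorification with duals of small quantum\\ and $\imath$quantum groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We categorify the entire idempotented small quantum group of finite type by a
$2$-category, in characteristic zero, whose $1$-morphisms all have adjoints. In
simply-laced type $q$ may be any root of unity other than $\pm1$. The same
construction categorifies small $\imath$quantum groups of quasi-split type AIII.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\paragraph{Background.}
Crane and Frenkel \cite{CF} proposed to build four-dimensional topological field
theories out of categorified quantum groups at roots of unity. For generic $q$,
the idempotented quantum group $\dot U_q(\g)$ is the Grothendieck ring of the
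$2$-category $\UC(\g)$ of Lauda \cite{La}, Khovanov--Lauda \cite{KL} and
Rouquier \cite{Ro}. The generators of $\UC(\g)$ are biadjoint, a property on
which much of its representation theory rests.

At a root of unity, the main tool has been Khovanov's hopfological algebra
\cite{Kh}. Using $p$-nilpotent derivations in characteristic $p$, Khovanov and
Qi \cite{KQ} categorified half of small quantum $\mathfrak{sl}_2$ when $q^2$ has
prime order $p$. Elias and Qi then categorified all of it \cite{EQ1}, as well as
its divided power form \cite{EQ2}. Stephens \cite{St} treated half of quantum
$\mathfrak{sl}_3$.

Three difficulties stand between these results and the goal. First, the order of
$q^2$ is tied to the characteristic. Khovanov and Qi asked for a version in
characteristic zero and for general order. Laugwitz and Qi \cite{LQ} have
categorified all cyclotomic rings, but this does not by itself make a power of
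the generator $E$ vanish. Second, the cups and caps of $\UC(\mathfrak{sl}_2)$
are not in general killed by the differential of \cite{EQ1}, so they do not give
adjunctions in the derived category. Third, Grothendieck groups are computed in
\cite{EQ1} from positivity of gradings, and Qi \cite{Qi} has recently shown that
positivity alone does not determine them.

In this paper we use a curvature in place of the derivation. Let $\ell\geq2$ be
the intended order of $q^2$. In each weight $\la$ we choose a bubble $W_\la$ of
degree $2\ell$, namely a power sum. We then form a $2$-category $\KC$ whose
$1$-morphisms from $\la$ to $\mu$ are \emph{all} matrix factorizations of
$W_\mu-W_\la$ in $\UC(\g)$. Adjoints are inherited from $\UC(\g)$. The content
of our theorem is that $\KC$ is small: each of its morphism categories is glued
from finitely many pieces, and it decategorifies to the small quantum group.

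The ingredients have a history. Power sum potentials come from the link homology
of Khovanov and Rozansky \cite{KR}, and their relation to categorified quantum
groups is studied in \cite{CGR}. Bicategories of matrix factorizations and their
adjoints were developed by Carqueville and Murfet \cite{CM}. The closest
construction to ours is that of Cautis, Lauda and Sussan \cite{CLS}, who use
complexes in $\UC(\g)$ curved by bubbles in order to deform link homology. Our
proofs use the standard modules of Kato, McNamara and
Brundan--Kleshchev--McNamara \cite{Ka,Mc,BKM}, and the triangular bases of
Brundan \cite{Br} and Brundan--Wang--Webster \cite{BWW}.

\paragraph{Outline.}
Let $\Phi_\ell$ be the cyclotomic polynomial, and set
\[ \OO:=\Z[1/\ell][q]/(\Phi_\ell(q^2)). \]
Let $\g$ be a simple Lie algebra whose lacing number is a proper divisor of
$\ell$. This is no restriction in simply-laced type, and it holds in every type
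for the roots of unity of Chern--Simons theory. Our main result (Theorem
\ref{thm-main} and Corollary \ref{cor-main}) is an isomorphism of idempotented
algebras
\[ K_0(\KC)\otimes_{\Z[q^{\pm1}]}\OO\;\cong\;\dot u_{\OO}(\g). \]
In $\KC$ every $1$-morphism has both adjoints, and the nilpotence relations of
$\dot u_\OO(\g)$ hold because the corresponding $1$-morphisms are zero. The
proof uses only a few properties of $\UC(\g)$. It therefore applies, for odd
$\ell$, to the $2$-$\imath$quantum groups of \cite{BWW} in quasi-split type
AIII, and categorifies their small forms.

The main obstacle is that the standard modules of $\UC(\g)$ are not finitely
presented, since a cup can carry any number of dots. We show that the curvature
removes this infinity: the standard objects become honest $1$-morphisms of
$\KC$, and they give a finite semiorthogonal decomposition (Theorem
\ref{thm-sod}). No positivity is needed.

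In one respect our statement is weaker than that of \cite{EQ1}. The relation
$\Phi_\ell(q^2)=0$ does not hold in $K_0(\KC)$ itself. What holds is
$q^{2\ell}=1$, and we compute the direct factor of $K_0(\KC)[1/\ell]$ on which
$q^2$ is primitive. We do not categorify the coproduct, and we construct no
manifold invariants.

Chapter \ref{sec-mf} collects what we need about factorizations, and Chapter
\ref{sec-klr} studies them over KLR algebras. In Chapter \ref{sec-pot} we
construct the potentials and define $\KC$. The semiorthogonal decomposition is
proved in Chapter \ref{sec-fil}. In Chapter \ref{sec-decat} we compute the
Grothendieck ring, and realize the simple modules of all dominant highest
weights as numerical Grothendieck groups (Theorem \ref{thm-simple}).

\section{Matrix factorizations}\label{sec-mf}

We fix an algebraically closed field $\Bbbk$ of characteristic zero and an
integer $\ell\geq 2$. The upward grading shift is written $q$. A subscript $\OO$
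denotes base change from $\Z[q^{\pm1}]$ to $\OO$. Since
$\prod_{a=1}^{\ell-1}(1-q^{2a})=\ell$ in $\OO$,
\begin{equation}\label{eqn-unit}
1-q^{2a}\ \text{ is a unit of $\OO$ for } 0<a<\ell .
\end{equation}
The letter $\Lambda$ always denotes a graded polynomial ring over $\Bbbk$ on
generators of positive degree, finitely many in each degree. We allow
$\Lambda=\Bbbk$.

\subsection{Homotopy and derived categories}

Let $\AC$ be an additive, idempotent complete, $\Bbbk$-linear category with a
grading shift. Assume that its graded morphism spaces $\HOM(X,Y)$ are finite
dimensional in each degree, so that $\AC$ is Krull--Schmidt. Its split
Grothendieck group is written $K_0'(\AC)$. A \emph{module} is a graded
contravariant functor from $\AC$ to graded vector spaces, and objects of $\AC$
are regarded as projective modules. A graded algebra stands for its category of
finitely generated graded projective modules.

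\begin{defn}
Let $W$ be a central element of $\AC$ of degree $2\ell$. A \emph{factorization}
of $W$ is a $\Z/2$-graded module $M=M^0\oplus M^1$ with an odd endomorphism $d$
of degree $\ell$ such that $d^2=W$. It is \emph{finite} if $M^0,M^1\in\AC$.
\end{defn}

Morphisms are even maps of degree zero commuting with $d$, and those of the form
$dh+hd$ are null-homotopic. The homotopy category is triangulated, and $M[1]$ is
$q^{-\ell}M$ with the parity reversed. We write $\HMF(\AC)$ for the full
subcategory of finite factorizations, leaving $W$ implicit. A module killed by
$W$ is regarded as an even factorization with $d=0$.

Following Positselski \cite{Po}, let $\DC(\AC)$ be the quotient of the homotopy
category of all factorizations by the thick subcategory generated by
totalizations of short exact sequences. Short exact sequences give exact
triangles in $\DC(\AC)$. An exact functor on modules which respects the
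potentials induces a triangulated functor on these categories. So does a biexact
product under which the potentials add. All our triangulated subcategories are
closed under isomorphisms and grading shifts.

Call a finite factorization \emph{minimal} if $d$ lies in the radical of $\AC$.

\begin{lemma}\label{lemma-basic}
\begin{itemize}
\item[(i)] If $Y$ is finite, then $\Hom_{\DC(\AC)}(Y,M)$ is the space of
homotopy classes of morphisms. The category $\HMF(\AC)$ is a thick subcategory
of $\DC(\AC)$.
\item[(ii)] Every finite factorization is homotopy equivalent to a minimal one.
A minimal contractible factorization is zero.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The functor $\HOM(Y,-)$ is exact, so it sends totalizations of short exact
sequences to acyclic complexes. This gives the first claim. The endomorphism
algebra of $(Y,d)$ is finite dimensional, so idempotents up to homotopy lift to
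idempotents, and these split. Hence $\HMF(\AC)$ is idempotent complete, and
therefore thick.

(ii) Suppose that a component of $d$ on an indecomposable summand $P$ is
invertible. Then $P\oplus d(P)$ is a contractible subfactorization which splits
off in $\AC$, and we may pass to the quotient. This process terminates. If $d$
is in the radical and $1=dh+hd$, then $1$ is in the radical.
\end{proof}

For a finite factorization $X$, set
\[ \chi(X):=[X^0]-q^{\ell}[X^1]\in K_0'(\AC)_\OO . \]
Because $q^{2\ell}=1$, this vanishes on the factorizations $P\oplus d(P)$ above,
and hence on all contractible ones. It changes sign under $[1]$ and is additive
on cones. We obtain an $\OO$-linear map
\[ \chi\colon K_0(\HMF(\AC))_\OO\longrightarrow K_0'(\AC)_\OO . \]

\subsection{Koszul factorizations}

Let $M$ be a $\Z/2$-graded module with an odd endomorphism $d_M$ of degree
$\ell$. Let $z,w$ be even endomorphisms whose degrees add up to $2\ell$, which
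commute with each other and with $d_M$, and which satisfy $d_M^2+zw=W$. Define a
factorization $M\{z,w\}:=M\oplus\theta M$, where $\theta$ is an odd symbol of
degree $\deg(z)-\ell$, by
\[ d(m)=d_Mm+\theta wm,\qquad d(\theta m)=zm-\theta d_Mm . \]
The construction can be iterated with commuting endomorphisms, in any order.
Each step multiplies $\chi$ by $1-q^{\deg z}$. Note that $M\{z,0\}$ is the cone
of $z$.

\begin{lemma}\label{lemma-koszul}
If $z$ is injective, then $M\{z,w\}\cong M/zM$ in $\DC(\AC)$.
\end{lemma}

\begin{proof}
The kernel of the projection is $zM\oplus\theta M$. It is contracted by the
homotopy $h(zm)=\theta m$, $h(\theta m)=0$.
\end{proof}

\subsection{Symmetric polynomials}

The first argument in the next proof is the usual one for isolated singularities
(compare \cite{Dy}). The second is the localization argument of equivariant
$K$-theory \cite{Se}.

\begin{lemma}\label{lemma-poly}
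Let $S=\Bbbk[z_1,\dots,z_r]$, where each $\deg z_a$ is even and
$0<\deg z_a<2\ell$. Suppose that the partial derivatives of $W\in S$ generate an
ideal of finite codimension. Regard $\Lambda$ as an $S\otimes\Lambda$-module on
which each $z_a$ acts by zero.
\begin{itemize}
\item[(i)] $\HMF(S\otimes\Lambda)$ is the thick subcategory of
$\DC(S\otimes\Lambda)$ generated by $\Lambda$.
\item[(ii)] The map $\chi\colon K_0(\HMF(S\otimes\Lambda))_\OO\to\OO$ is an
isomorphism.
\end{itemize}
\end{lemma}

\begin{proof}
Write $W=\sum z_aw_a$. By Lemma \ref{lemma-koszul}, $\Lambda$ is isomorphic to
the finite factorization $(S\otimes\Lambda)\{z_1,w_1\}\cdots\{z_r,w_r\}$. Thus
$\chi(\Lambda)=\prod(1-q^{\deg z_a})$, which is a unit by \eqref{eqn-unit}.

Let $X$ be finite. We claim that $X/(z_1,\dots,z_r)X$ lies in the triangulated
subcategory generated by $\Lambda$. It is a finite factorization of $0$ over
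$\Lambda$, so it is induced from one, say $X'$, over a subring $\Lambda'$ in
finitely many of the variables. Now $X'$ is an extension of $X'/\ker d$ by
$\ker d$. Both have zero differential and a finite free resolution over
$\Lambda'$. The claim follows, since $\Lambda$ is flat over $\Lambda'$.

(i) Differentiating the matrix equation $d^2=W$ shows that
$\partial W/\partial z_a$ is null-homotopic on every finite factorization. Hence
so is $z_a^N$ for large $N$. Therefore $X$ is a summand of
\[ X\{z_1^N,0\}\cdots\{z_r^N,0\}\cong X/(z_1^N,\dots,z_r^N)X, \]
which has a finite filtration by shifts of $X/(z_1,\dots,z_r)X$.

(ii) Taking $N=1$ in the last display, we find that
$\prod(1-q^{\deg z_a})[X]$ is a multiple of $[\Lambda]$. So $[\Lambda]$
generates the Grothendieck group over $\OO$, and $\chi$ sends it to a unit.
\end{proof}

Let $\sym_m=\Bbbk[e_1,\dots,e_m]$ be the ring of symmetric polynomials in $m$
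variables, with power sums $p_k$ and complete symmetric polynomials $h_k$.

\begin{lemma}\label{lemma-sym}
If $m\geq k$, then $\partial p_k/\partial e_k$ is a nonzero constant. If $m<k$,
the partial derivatives of $p_k$ generate an ideal of finite codimension in
$\sym_m$.
\end{lemma}

\begin{proof}
Put $e(t)=\sum e_jt^j$. Differentiating
$\log e(t)=\sum(-1)^{k-1}p_kt^k/k$ gives
\[ \partial p_k/\partial e_j=(-1)^{j-1}k\,h_{k-j}. \]
This proves the first statement. Suppose that $h_{k-1},\dots,h_{k-m}$ vanish at
a point. The identity $e(-t)\sum h_jt^j=1$ shows that all later $h_j$ vanish
there too. Then $1/e(-t)$ is a polynomial, so the point is the origin.
\end{proof}

\section{Factorizations over KLR algebras}\label{sec-klr}

Let $J$ be a Cartan datum of finite type, with Cartan matrix $(a_{ij})$. For a
root $\beta$ put $d_\beta=\beta\cdot\beta/2$, normalized to be $1$ on the short
roots of each component, and put $d_j=d_{\alpha_j}$. For the rest of the paper
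we assume that
\begin{equation}\label{eqn-assume}
\text{each $d_j$ divides $\ell$ and is smaller than $\ell$.}
\end{equation}
Thus $\ell_\beta:=\ell/d_\beta$ and $\ell_j:=\ell/d_j$ are integers, and at
least $2$.

\subsection{Standard modules}

Let $R(\nu)$ be the KLR algebra of weight $\nu$, as in \cite{BKM}. It has
idempotents $e(\bi)$ indexed by words of weight $\nu$, dots $x_r$ and crossings
$\psi_r$. A dot on a strand labeled $j$ has degree $2d_j$. The square of a
crossing with labels $i\neq j$ is $1$ if $a_{ij}=0$, and otherwise is
\begin{equation}\label{eqn-Q}
Q_{ij}(x_r,x_{r+1})=\pm\bigl(x_r^{-a_{ij}}-x_{r+1}^{-a_{ji}}\bigr).
\end{equation}
We identify left and right modules using the anti-automorphism which fixes the
generators. Write $P_\bi$ for the projective module of $e(\bi)$, and $\circ$ for
the induction product, which is biexact. The algebra $R(\nu)$ is finite over its
center.

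Fix a convex order $\prec$ on the positive roots. A \emph{Kostant partition} of
$\nu$ is a family $\pi=(m_\beta)$ of natural numbers with
$\sum m_\beta\beta=\nu$. We call it \emph{restricted} if $m_\beta<\ell_\beta$
for all $\beta$. The following is proved in \cite[Sections 2--4]{BKM}, building
on \cite{Ka,Mc}. See \cite{Kl} for the formulation of (iii) by ideals.

\begin{thm}\label{thm-bkm}
\begin{itemize}
\item[(i)] For each positive root $\beta$ there is a finitely generated
$R(\beta)$-module $\Delta(\beta)$ with endomorphism ring $\Bbbk[z]$, where
$\deg z=2d_\beta$. It is free over $\Bbbk[z]$, and
$L(\beta):=\Delta(\beta)/z\Delta(\beta)$ is simple. If $\beta=\gamma+\gamma'$
with $\gamma,\gamma'\ne0$, and $L(\beta)$ has nonzero restriction to
$R(\gamma)\otimes R(\gamma')$, then $\gamma$ is a sum of roots $\prec\beta$ and
$\gamma'$ is a sum of roots $\succ\beta$. No nonzero weight is a sum of both
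kinds.
\item[(ii)] For each Kostant partition $\pi$ there is a summand $\Delta(\pi)$ of
a shift of the ordered product of the $\Delta(\beta)^{\circ m_\beta}$. Its
endomorphism ring is $S_\pi=\bigotimes_\beta\sym_{m_\beta}$, acting by symmetric
polynomials in the endomorphisms $z$ of the factors. It is free over $S_\pi$,
and $\Delta(\pi)\otimes_{S_\pi}\Bbbk$ is a shift of the ordered product of the
$L(\beta)^{\circ m_\beta}$.
\item[(iii)] The algebra $R(\nu)$ has finite global dimension. It has a chain of
two-sided ideals with one layer for each $\pi$, and this layer is a finite
direct sum of shifts of $\Delta(\pi)$.
\item[(iv)] The classes $[\Delta(\pi)]$ are a $\Z[q^{\pm1}]$-basis of
$K_0'(R(\nu))$. They are the ordered products of the divided powers
$r_\beta^{m_\beta}/[m_\beta]_{q^{d_\beta}}!$, where $r_\beta=[\Delta(\beta)]$.
If $\beta$ is not simple, there are positive roots $\gamma,\gamma'$ with sum
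$\beta$, and an integer $1\le a\leq\max_j d_j$, such that
\[ [a]_q\,r_\beta=r_\gamma r_{\gamma'}-q^{-\gamma\cdot\gamma'}r_{\gamma'}r_\gamma .\]
\end{itemize}
\end{thm}

\begin{cor}\label{cor-span}
If $\pi$ is restricted, then $[\Delta(\pi)]$ is an $\OO$-linear combination of
the classes $[P_\bi]$.
\end{cor}

\begin{proof}
Use (iv) and induction on height. The quantum integers by which one divides are
units, by \eqref{eqn-unit} and \eqref{eqn-assume}.
\end{proof}

\subsection{The potential on a standard module}

Given scalars $c=(c_j)_{j\in J}$, define a central element of degree $2\ell$ in
$R(\nu)$ by
\begin{equation}\label{eqn-W}
W=\sum_{\bi}\sum_r c_{i_r}x_r^{\ell_{i_r}}e(\bi).
\end{equation}
These potentials add under induction. For $\beta=\sum n_j\alpha_j$, put
$c(\beta)=\sum n_jc_j$. We assume that $c$ is \emph{regular}, meaning that
$c(\beta)\neq0$ for every positive root $\beta$.

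\begin{lemma}\label{lemma-root}
The potential acts on $\Delta(\beta)$ as $\kappa_\beta z^{\ell_\beta}$, with
$\kappa_\beta\neq0$.
\end{lemma}

\begin{proof}
By degree, $W$ acts in this way for some scalar $\kappa_\beta$. Consider the
ungraded module $F=\Delta(\beta)/(z-1)\Delta(\beta)$. Here $W$ acts by
$\kappa_\beta$, and $\dim e(\bi)F=\dim e(\bi)L(\beta)$ for all $\bi$.

The dots are not all nilpotent on $F$. Otherwise every central element of
positive degree, acting as a multiple of a power of $z$, would kill
$\Delta(\beta)$, and $\Delta(\beta)$ would be finite dimensional. So we may
choose a joint eigenvector $v\in e(\bi)F$ of the dots such that one of the
eigenvalues $s_r$ of $x_r^{\ell_{i_r}}$, call it $s$, is nonzero.

Suppose that $s_r\neq s_{r+1}$. Then there is a joint eigenvector in which the
labels and eigenvalues at positions $r$ and $r+1$ are exchanged. If
$i_r=i_{r+1}$, apply $\psi_rx_r-x_r\psi_r$, which swaps the two dots and has
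square $1$. If $i_r\neq i_{r+1}$, apply $\psi_r$. The result is nonzero because
$\psi_r^2v\neq0$: by \eqref{eqn-assume}, the polynomial \eqref{eqn-Q} divides
$x_r^{\ell_{i_r}}-x_{r+1}^{\ell_{i_{r+1}}}$.

Let $\gamma$ be the sum of the $\alpha_{i_r}$ with $s_r=s$. By such exchanges we
can move all of these positions to the beginning of the word, or all of them to
the end. If $\gamma\neq\beta$, then $L(\beta)$ has nonzero restriction to both
$R(\gamma)\otimes R(\beta-\gamma)$ and $R(\beta-\gamma)\otimes R(\gamma)$. This
contradicts Theorem \ref{thm-bkm}(i). Hence every $s_r$ equals $s$, and
$\kappa_\beta=s\,c(\beta)$.
\end{proof}

It follows that $W$ acts on $\Delta(\pi)$ as
$\sum_\beta\kappa_\beta p_{\ell_\beta}\in S_\pi$, where the term indexed by
$\beta$ lies in the factor $\sym_{m_\beta}$. We give $S_\pi$ this potential.

\begin{cor}\label{cor-strata}
If $\pi$ is not restricted, then $\HMF(S_\pi\otimes\Lambda)=0$. If $\pi$ is
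restricted, then Lemma \ref{lemma-poly} applies to $S_\pi$.
\end{cor}

\begin{proof}
Apply Lemma \ref{lemma-sym}. In the first case a partial derivative of the
potential is a nonzero constant, and it is null-homotopic. In the second, the
generators of $S_\pi$ have degrees $2d_\beta j$ with $0<j<\ell_\beta$.
\end{proof}

\subsection{Generation by Koszul words}

For a word $\bi$ of length $n$, define the \emph{Koszul word}
\[ \oK_\bi:=P_\bi\{x_1,c_{i_1}x_1^{\ell_{i_1}-1}\}\cdots
   \{x_n,c_{i_n}x_n^{\ell_{i_n}-1}\}. \]
We use the same symbol after extending scalars to $\Lambda$. We have
$\oK_\bi\circ\oK_\bj\cong\oK_{\bi\bj}$, and $\chi(\oK_\bi)$ is a unit multiple
of $[P_\bi]$.

Let $X$ be a finite factorization over $R(\nu)\otimes\Lambda$. Multiplying $X$
by the ideals of Theorem \ref{thm-bkm}(iii) gives a finite filtration by
subfactorizations, with layers
\begin{equation}\label{eqn-layers}
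\Delta(\pi)\otimes_{S_\pi}N_\pi(X).
\end{equation}
Here $N_\pi(X)$ is the space of homomorphisms from $\Delta(\pi)\otimes\Lambda$
to the layer. It is a finite factorization over $S_\pi\otimes\Lambda$. Since
$N_\pi$ comes from an additive functor on projective modules, it is a
triangulated functor. In $K_0'(R(\nu)\otimes\Lambda)_\OO=K_0'(R(\nu))_\OO$ we
have
\begin{equation}\label{eqn-chi-layers}
\chi(X)=\sum_\pi\chi(N_\pi(X))\,[\Delta(\pi)].
\end{equation}

\begin{prop}\label{prop-generation}
The category $\HMF(R(\nu)\otimes\Lambda)$ is the thick subcategory of
$\DC(R(\nu)\otimes\Lambda)$ generated by the Koszul words. It contains
$\Delta(\pi)\otimes_{S_\pi}N$ for all $N\in\HMF(S_\pi\otimes\Lambda)$. It is
zero if $\nu$ has no restricted Kostant partition.
\end{prop}

\begin{proof}
Let $\TC_\Lambda$ be the thick subcategory generated by the Koszul words, taken
in all weights at once. Then $\TC_\Bbbk$ is closed under $\circ$.

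\emph{Step I.} Suppose that $L(\beta)\in\TC_\Bbbk$ for each root $\beta$
occurring in $\pi$. We claim that
$\Delta(\pi)\otimes_{S_\pi}N\in\TC_\Lambda$ for all finite $N$. If $\pi$ is not
restricted, then $N$ is contractible. Otherwise, by Lemma \ref{lemma-poly}(i)
and exactness of the tensor product, it is enough to take $N=\Lambda$. The
result is then a product of modules $L(\beta)$ tensored with $\Lambda$, which
lies in $\TC_\Lambda$.

\emph{Step II.} We prove that $L(\beta)\in\TC_\Bbbk$ by induction on height. By
Corollary \ref{cor-span}, some $[P_\bi]$ has a nonzero coefficient in $\OO$ at
the basis element $[\Delta(\beta)]$. Let $N=N_\pi(\oK_\bi)$, where $\pi$ has the
single part $\beta$. By \eqref{eqn-chi-layers} we have $\chi(N)\neq0$, so $N$ is
not contractible. The other Kostant partitions of $\beta$ involve only roots of
smaller height. By Step I, all other layers of $\oK_\bi$ lie in $\TC_\Bbbk$.
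Hence so does $\Delta(\beta)\otimes_{\Bbbk[z]}N$.

Put $V_a=\Bbbk[z]/(z^a)$. By Smith normal form and Lemma \ref{lemma-koszul}, $N$
has a summand isomorphic to a shift of $V_a$, with $0<a<\ell_\beta$. Up to
grading shifts there are exact sequences
\[ 0\to V_a\to V_{a+1}\oplus V_{a-1}\to V_a\to0 \]
of modules killed by $z^{\ell_\beta}$. Descending on $a$, the thick subcategory
generated by $N$ contains $V_1$. Therefore
$L(\beta)=\Delta(\beta)\otimes_{\Bbbk[z]}V_1$ lies in $\TC_\Bbbk$.

\emph{Step III.} Step I now applies to every $\pi$. By \eqref{eqn-layers}, every
finite factorization lies in $\TC_\Lambda$. The reverse inclusion is Lemma
\ref{lemma-basic}(i). The last assertion follows from \eqref{eqn-layers} and
Corollary \ref{cor-strata}.
\end{proof}

\begin{prop}\label{prop-K0-klr}
The map $\chi$ is injective on $K_0(\HMF(R(\nu)\otimes\Lambda))_\OO$. This
module is spanned by the Koszul words, and its image has as a basis the
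$[\Delta(\pi)]$ with $\pi$ restricted.
\end{prop}

\begin{proof}
By \eqref{eqn-layers} and Proposition \ref{prop-generation}, each class $\xi$
satisfies $\xi=\sum_\pi\Delta(\pi)\otimes N_\pi(\xi)$. Suppose that
$\chi(\xi)=0$. By \eqref{eqn-chi-layers}, each $\chi(N_\pi(\xi))$ vanishes. By
Corollary \ref{cor-strata}, so does each $N_\pi(\xi)$, and thus $\xi=0$.

The same two results place the image of $\chi$ inside the span of the restricted
$[\Delta(\pi)]$. By Corollary \ref{cor-span}, this span is contained in the span
of the $\chi(\oK_\bi)$.
\end{proof}

\section{Potentials on $\UC$}\label{sec-pot}

We first isolate the properties of categorified quantum groups that will be
used.

\subsection{$2$-categories of Brauer type}

Let $\tau$ be an involution of the Cartan datum $J$. Consider a graded
$\Bbbk$-linear $2$-category $\UC$ with generating $1$-morphisms $B_j\one_\la$
for $j\in J$. Its $1$-morphisms are the summands of finite sums of shifts of
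words $B_\bi\one_\la$. Its $2$-morphisms are generated by dots, crossings, cups,
caps and the rings $\Lambda_\la:=\END(\one_\la)$. We let $\Lambda_\la$ act in
the rightmost region of a diagram.

A \emph{matching} of two words, placed at the bottom and top of a strip, pairs
up their letters. A pair consists either of equal letters on opposite sides (a
\emph{through strand}), or of letters $j,\tau j$ on the same side (a cup or a
cap). A \emph{reduced} diagram realizes a matching with the fewest crossings and
no closed components.

\begin{defn}\label{def-brauer}
We say that $\UC$ is \emph{of Brauer type} over $J$ if the following hold.
\begin{itemize}
\item[(B1)] The cups and caps make $B_j$ and $B_{\tau j}$ biadjoint up to shift.
A dot slides across a cup or cap up to a sign.
\item[(B2)] Each $\Lambda_\la$ is a polynomial ring on generators of positive
degree, finitely many in each degree.
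\item[(B3)] Choose a reduced diagram for each matching of $\bi$ and $\bj$, and a
point on each of its strands. The diagrams obtained by placing dots at these
points are a $\Lambda_\la$-basis of $\HOM(B_\bi\one_\la,B_\bj\one_\la)$. Sliding
a dot through a crossing changes a dotted reduced diagram by a combination of
basis diagrams with fewer crossings.
\item[(B4)] The algebra of $2$-morphisms between words of length $n$ with source
$\la$, modulo those factoring through shorter words, is isomorphic to
\[ C_n:=\bigoplus_{\mathrm{ht}(\nu)=n}R(\nu)\otimes\Lambda_\la . \]
The isomorphism preserves the idempotents, the dots and $\Lambda_\la$.
\end{itemize}
\end{defn}

\begin{eg}\label{eg-U}
Let $\g$ be a simple Lie algebra with Cartan datum $I$, and let $\UC(\g)$ be its
$2$-category \cite{KL,Ro} for the polynomials \eqref{eqn-Q}. Let $J$ be two
unlinked copies of $I$, exchanged by $\tau$, so that the $B_j$ are the
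$\mathcal E_i$ and the $\mathcal F_i$. Property (B1) is part of the definition.
Properties (B2) and (B3) are the straightening rule of \cite[Section 3.2]{KL}
and the nondegeneracy theorem \cite{We1,We2}.

Modulo shorter words, a crossing of an upward and a downward strand is
invertible, and dots slide through it. The upward strands satisfy the KLR
relations, as do the downward ones after rescaling crossings. Together with (B3)
this gives (B4). By \cite{KL} and nondegeneracy, $K_0'(\UC(\g))$ is Lusztig's
$\Z[q^{\pm1}]$-form of $\dot U_q(\g)$.
\end{eg}

\begin{eg}\label{eg-iU}
Let $J$ have type $A_n$, $n\geq1$, and let $\tau$ be the flip of the Dynkin
diagram. This is quasi-split type AIII, where we include the split case $n=1$.
Let $\UC^\imath$ be the $2$-$\imath$quantum group of Brundan, Wang and Webster,
with the parameters in the introduction of \cite{BWW}. Property (B1) is among
its defining relations. Properties (B2)--(B4) are its straightening rule,
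nondegeneracy theorem and triangular basis \cite[Sections 5 and 6]{BWW}. It is
also proved there that $K_0'(\UC^\imath)$ is the $\Z[q^{\pm1}]$-form of the
idempotented $\imath$quantum group $\dot U^\imath$, with $[B_j\one_\la]$ the
standard generator $b_j1_\la$.
\end{eg}

\subsection{Power sums of bubbles}

\begin{defn}
A \emph{regular potential} on $\UC$ is a family of elements
$W_\la\in\Lambda_\la$ of degree $2\ell$ with the following property. There is a
regular family $c=(c_j)$ such that
\[ W_\mu-W_\la=c_j\,x^{\ell_j} \]
on every generator $\one_\mu B_j\one_\la$, where $x$ is the dot.
\end{defn}

\begin{prop}\label{prop-potential}
Under assumption \eqref{eqn-assume}, $\UC(\g)$ has a regular potential. If
$\ell$ is odd, so does $\UC^\imath$.
\end{prop}

\begin{proof}
For $i\in I$, let $O_i(u)\in1+u^{-1}\Lambda_\la[[u^{-1}]]$ be the generating
function of the counterclockwise $i$-bubbles, divided by its leading term.
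Define $p_{i,k}$ by
\[ \log O_i(u)=-\sum_{k\geq1}p_{i,k}u^{-k}/k . \]
The bubble slide relations (see \cite[Section 3.1]{KL} and
\cite[Section 2]{BWW}) say that $O_i(u)$ on the left of an upward $j$-strand
equals $O_i(u)$ on its right, multiplied by
\[ (1-xu^{-1})^2\ \text{ if } i=j,\qquad
   (1-x^{-a_{ji}}u^{a_{ij}})^{-1}\ \text{ if } a_{ij}<0,\qquad
   1\ \text{ if } a_{ij}=0. \]
If $a_{ij}<0$, then $a_{ij}$ divides $\ell_i$ and
$a_{ji}\ell_i/a_{ij}=\ell_j$. Taking logarithms, in all three cases
$p_{i,\ell_i}$ on the left exceeds $p_{i,\ell_i}$ on the right by
$a_{ij}x^{\ell_j}$. Rotating the diagram gives the opposite sign for a downward
strand.

Choose a regular element $h=\sum b_i\alpha_i^\vee$ of the Cartan subalgebra, and
set $W_\la=\sum b_ip_{i,\ell_i}$. The constant is $\alpha_j(h)$ for
$\mathcal E_j$ and $-\alpha_j(h)$ for $\mathcal F_j$. This family is regular.

In $\UC^\imath$, the bubble slide is a defining relation \cite[Section 1]{BWW}.
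The corresponding factor is
$(1+xu^{-1})^{a_{\tau i,j}}(1-xu^{-1})^{-a_{ij}}$. For odd $\ell$, the element
$p_{i,\ell}$ therefore changes by $-(a_{ij}+a_{\tau i,j})x^\ell$. Choose the
$b_i$ so that $\sum_ib_ia_{ij}=1$ for all $j$. Then $W_\la=\sum b_ip_{i,\ell}$
has $c_j=-2$ for all $j$, which is regular.
\end{proof}

\subsection{The $2$-category $\KC$}

From now on, $\UC$ is of Brauer type and has a regular potential. The element
$W_\mu-W_\la$ is central in the category ${}_\mu\UC_\la$ of $1$-morphisms from
$\la$ to $\mu$. On a word it telescopes to the sum \eqref{eqn-W}.

\begin{defn}
The $2$-category $\KC$ has the same objects as $\UC$, and
${}_\mu\KC_\la:=\HMF({}_\mu\UC_\la)$ for the potential $W_\mu-W_\la$. Horizontal
composition is that of $\UC$, with differential $d\otimes1+1\otimes d$ and the
usual sign rule.
\end{defn}

The composite is a factorization because the bubbles in the middle region
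cancel. Composition is triangulated in each variable. Hence
$K_0(\KC):=\bigoplus K_0({}_\mu\KC_\la)$ is an idempotented ring, and since
$q^{2\ell}=1$ the map
\[ \chi\colon K_0(\KC)_\OO\longrightarrow K_0'(\UC)_\OO \]
is a homomorphism of algebras.

\begin{prop}\label{prop-adjoint}
Every $1$-morphism of $\KC$ has a left and a right adjoint.
\end{prop}

\begin{proof}
Let $(X,d)\in{}_\mu\KC_\la$. By (B1), $X$ has a right adjoint $X^\vee$ among the
$\Z/2$-graded $1$-morphisms of $\UC$. Let $d^\vee$ be the mate of $d$, formed
with the sign rule. Taking mates reverses composition with a sign on odd maps,
and keeps each bubble in its region. So $(d^\vee)^2=W_\la-W_\mu$, and
$(X^\vee,-d^\vee)$ lies in ${}_\la\KC_\mu$. Sliding $d$ across the unit or
counit turns it into $d^\vee$, so both commute with the differentials. Left
adjoints are constructed in the same way.
\end{proof}

The generators of the small quantum group will be lifted to
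\[ K_j:=B_j\{x,c_jx^{\ell_j-1}\},\qquad \chi(K_j)=(1-q^{2d_j})[B_j]. \]
We write $K_\bi:=K_{i_1}\cdots K_{i_n}$.

\section{Filtrations by length}\label{sec-fil}

In this chapter we fix a source $\la$ and drop $\one_\la$ from words. Put
$\AC=\bigoplus_\mu{}_\mu\UC_\la$ and $\KC_\la=\HMF(\AC)$. Let $\AC_{\leq n}$
consist of the summands of sums of shifted words of length at most $n$, and put
$\KC_{\leq n}=\HMF(\AC_{\leq n})$. This is a thick subcategory of $\DC(\AC)$,
being idempotent complete.

\subsection{Standardization}

We recall the formalism of \cite{Br,BWW}. Let $I_k$ be the ideal of morphisms
which factor through $\AC_{\leq k}$, with $I_{-1}=0$. For $X\in\AC$, define a
right and a left $C_k$-module by
\[ \Gamma_kX:=\bigoplus_{|\bj|=k}\HOM(B_\bj,X)/I_{k-1},\qquad
   \Gamma^kX:=\bigoplus_{|\bj|=k}\HOM(X,B_\bj)/I_{k-1}. \]

A \emph{cup diagram} is a basis diagram without caps, whose through strands have
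no dots, no critical points and no crossings with each other. Its cups may carry
dots. \emph{Cap diagrams} are defined dually. We choose the basis in (B3) to
consist of the composites $D\circ H\circ D'$, where $D$ is a cup diagram, $H$ is
a dotted permutation diagram, and $D'$ is a cap diagram.

\begin{lemma}\label{lemma-triangular}
We have $\Gamma_kB_\bi=\bigoplus_DD\cdot e(\bj_D)C_k$, where $D$ runs over the
cup diagrams from words $\bj_D$ of length $k$ to $\bi$, and each summand is a
shift of $e(\bj_D)C_k$. Dually, $\Gamma^kY$ is projective. Composition gives an
isomorphism
\[ \Gamma_kX\otimes_{C_k}\Gamma^kY\cong I_k(Y,X)/I_{k-1}(Y,X). \]
\end{lemma}

\begin{proof}
We show by induction that $I_k$ is spanned by the basis diagrams with at most
$k$ through strands. Given a composite through a word of length $k$, expand both
factors in the basis. The terms in which a factor has fewer than $k$ through
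strands lie in $I_{k-1}$. The others have the form $D\circ HH'\circ D'$, and
$HH'$ is a $\Lambda_\la$-combination of dotted permutation diagrams modulo
$I_{k-1}$. This proves the claim. The assertions can now be read off from the
basis when $X$ and $Y$ are words, and they pass to sums and summands.
\end{proof}

Consequently $\Delta_k(M):=M\otimes_{C_k}\Gamma^k(-)$ is an exact functor from
$C_k$-modules to $\AC$-modules. It respects the potentials, and so induces
\[ \Delta_k\colon\DC(C_k)\longrightarrow\DC(\AC). \]
Any $X\in\KC_{\leq n}$ has a filtration by the subfactorizations $I_k(-,X)$,
with layers
\begin{equation}\label{eqn-length}
\Delta_k(\Gamma_kX),\qquad 0\leq k\leq n.
\end{equation}
The top multiplicity $\overline X:=\Gamma_nX$ is the image of $X$ in the
quotient $\AC_{\leq n}/I_{n-1}$, and is a finite factorization over $C_n$. For a
word $\bi$ of length $n$, this sends $K_\bi$ to the Koszul word $\oK_\bi$.

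\subsection{Finiteness of standard objects}

For $k<n$ the module $\Gamma_kX$ is usually not finitely generated. The next
lemma shows that, for $X=K_\bi$, the dotted cups cancel in the derived category.

\begin{lemma}\label{lemma-cups}
The object $\Gamma_kK_\bi$ lies in the triangulated subcategory of $\DC(C_k)$
generated by the Koszul words of length $k$.
\end{lemma}

\begin{proof}
The factorization $\Gamma_kK_\bi$ is the iterated Koszul construction on
$\Gamma_kB_\bi$, with respect to the dots $x_1,\dots,x_n$ at the top of a
diagram. Filter $\Gamma_kB_\bi$ by the number of crossings of the cup diagram
$D$ in Lemma \ref{lemma-triangular}. This is a finite filtration by
$C_k$-submodules.

Place a dot at the top of $D$. If it lies on a cup, slide it to the chosen point
of that cup. Otherwise slide it to the bottom, where it becomes an element of
$C_k$. By (B1) and (B3), this introduces a sign in the first case, and error
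terms with fewer crossings in either case. So the dots preserve the filtration.
The associated graded module is a finite sum, over undotted cup diagrams $D$, of
shifts of
\[ \Bbbk[y_1,\dots,y_s]\otimes e(\bj_D)C_k,\qquad s=(n-k)/2. \]
The dots at the two ends of the $a$-th cup act as $\pm y_a$. The other dots act
by left multiplication by the dots of $C_k$.

Now apply the Koszul construction to one of these summands. The dot at the left
end of the $a$-th cup acts injectively. By Lemma \ref{lemma-koszul}, we may
delete its Koszul factor and set $y_a=0$. Since every $\ell_j\geq2$, the factor
at the right end then becomes $\{0,0\}$. After doing this for each cup, we are
left with $\oK_{\bj_D}\{0,0\}\cdots\{0,0\}$. This is a direct sum of $2^s$
shifts of $\oK_{\bj_D}$.
\end{proof}

\begin{prop}\label{prop-finite}
If $M\in\HMF(C_n)$, then $\Delta_n(M)$ lies in the thick subcategory generated
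by the $K_\bi$ with $|\bi|\leq n$. In particular it lies in $\KC_{\leq n}$. If
$|\bi|=n$, the cone of the quotient map $K_\bi\to\Delta_n(\oK_\bi)$ lies in
$\KC_{\leq n-1}$.
\end{prop}

\begin{proof}
Use induction on $n$. By \eqref{eqn-length}, the kernel of the quotient map has
layers $\Delta_k(\Gamma_kK_\bi)$ with $k<n$. By Lemma \ref{lemma-cups} and
induction, these lie in the thick subcategory generated by the $K_\bj$ with
$|\bj|<n$. This proves the last statement, and also the first one for
$M=\oK_\bi$. The general case follows from Proposition \ref{prop-generation}.
\end{proof}

\begin{thm}\label{thm-sod}
The functors $\Delta_n\colon\HMF(C_n)\to\KC_\la$ are fully faithful. Their
images form a semiorthogonal decomposition: they generate $\KC_\la$ as a
triangulated category, and
\[ \Hom(\Delta_k(M),\Delta_n(M'))=0\quad\text{for } k<n. \]
The image of $\Delta_n$ is zero when
$n>\sum_\beta(\ell_\beta-1)\,\mathrm{ht}(\beta)$, where $\beta$ runs over the
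positive roots of $J$.
\end{thm}

\begin{proof}
The module $\Delta_n(M)$ vanishes on words of length less than $n$, and agrees
with $M$ on words of length $n$. By Yoneda's lemma, for $Y\in\KC_{\leq n}$ there
is a natural isomorphism of complexes
\[ \HOM(Y,\Delta_n(M))\cong\HOM_{C_n}(\overline Y,M). \]
By Lemma \ref{lemma-basic}(i) and Proposition \ref{prop-finite}, the functor
$\Delta_n\colon\HMF(C_n)\to\KC_{\leq n}$ is therefore right adjoint to
$Y\mapsto\overline Y$. The latter kills $\KC_{\leq n-1}$, which gives the
semiorthogonality.

For $|\bi|=n$, the unit of adjunction on $K_\bi$ is the quotient map of
Proposition \ref{prop-finite}, so its image in $\HMF(C_n)$ is invertible. By the
triangle identity, the counit is invertible on $\oK_\bi$. By Proposition
\ref{prop-generation} it is invertible on all of $\HMF(C_n)$. Hence $\Delta_n$
is fully faithful.

Let $X\in\KC_{\leq n}$, and let $Z$ be a minimal factorization in $\AC_{\leq n}$
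representing the cone of the unit $X\to\Delta_n(\overline X)$. Then
$\overline Z$ is contractible. It is also minimal, because a full functor
preserves radical morphisms. By Lemma \ref{lemma-basic}(ii) we have
$\overline Z=0$. Thus the identity of the underlying object of $Z$ lies in
$I_{n-1}$, and $Z\in\KC_{\leq n-1}$. Generation follows by induction on $n$.

Finally, a weight whose height exceeds the stated bound has no restricted
Kostant partition. The vanishing follows from Proposition
\ref{prop-generation}.
\end{proof}

\begin{eg}
Let $\g=\mathfrak{sl}_2$, and write $K_E,K_F$ for the two generators. In
$\HMF(C_2)$ we have $\oK_{EF}\cong\oK_{FE}$. Call its standardization
$\Theta_\la$. The cups into $\mathcal{EF}\one_\la$ and $\mathcal{FE}\one_\la$
have degrees $1-\la$ and $1+\la$. The proof of Lemma \ref{lemma-cups} gives
exact triangles
\begin{align*}
q^{1-\la}(\one_\la\oplus q^2\one_\la[1])&\longrightarrow K_EK_F\one_\la
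   \longrightarrow\Theta_\la,\\
q^{1+\la}(\one_\la\oplus q^2\one_\la[1])&\longrightarrow K_FK_E\one_\la
   \longrightarrow\Theta_\la .
\end{align*}
Subtracting their classes, we get
$[K_EK_F\one_\la]-[K_FK_E\one_\la]=(1-q^2)^2[\la]_q[\one_\la]$. This is the
commutator relation for the rescaled generators $(1-q^2)E$ and $(1-q^2)F$.
\end{eg}

\section{Decategorification}\label{sec-decat}

\subsection{Small forms}

\begin{defn}
The \emph{small form} of $K_0'(\UC)_\OO$ is the $\OO$-subalgebra generated by
the classes $[\one_\la]$ and $[B_j\one_\la]$.
\end{defn}

For $\UC(\g)$ this is the subalgebra generated by the $1_\la$, $E_i1_\la$ and
$F_i1_\la$ in Lusztig's divided power form. It is the idempotented small quantum
group $\dot u_\OO(\g)$; see \cite[Chapter 36]{Lu} and \cite[Section 6.1]{EQ1}.
For $\UC^\imath$ it is the subalgebra $\dot u^\imath_\OO$ generated by the
$1_\la$ and $b_j1_\la$. Small $\imath$quantum groups were introduced by Bao and
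Sale \cite{BS}.

\subsection{The Grothendieck ring}

\begin{thm}\label{thm-main}
Let $\UC$ be of Brauer type over a Cartan datum $J$ of finite type satisfying
\eqref{eqn-assume}, and let it have a regular potential. Then $\chi$ is an
isomorphism of algebras from $K_0(\KC)_\OO$ onto the small form of
$K_0'(\UC)_\OO$. For each $\la$, the $\OO$-module $K_0(\KC_\la)_\OO$ is free of
rank $\prod_\beta\ell_\beta$, the product being over the positive roots of $J$.
\end{thm}

\begin{proof}
Fix $\la$. By Theorem \ref{thm-sod} and its proof, there are split exact
sequences
\[ 0\to K_0(\KC_{\leq n-1})_\OO\to K_0(\KC_{\leq n})_\OO
    \to K_0(\HMF(C_n))_\OO\to0, \]
in which the surjection is $\xi\mapsto\overline\xi$. By Proposition
\ref{prop-K0-klr}, the last term is free, of rank the number of restricted
Kostant partitions of total height $n$. This gives the rank.

The last term is also spanned by the $\oK_\bi$. By induction on $n$, the module
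$K_0(\KC_\la)_\OO$ is spanned by the $[K_\bi]$. Since $\chi(K_\bi)$ is a unit
multiple of $[B_\bi]$, the image of $\chi$ is the small form.

Suppose that $\xi\in K_0(\KC_{\leq n})_\OO$ and $\chi(\xi)=0$. By the
Krull--Schmidt property, $K_0'(\AC_{\leq n})$ is a direct summand of
$K_0'(\AC)$. So $\chi(\xi)$ already vanishes in $K_0'(\AC_{\leq n})_\OO$.
Passing to the quotient by $I_{n-1}$ gives $\chi(\overline\xi)=0$. By
Proposition \ref{prop-K0-klr} we have $\overline\xi=0$, so that
$\xi\in K_0(\KC_{\leq n-1})_\OO$. By induction, $\xi=0$.
\end{proof}

\begin{cor}\label{cor-main}
\begin{itemize}
\item[(i)] Let $\g$ be a simple Lie algebra whose lacing number is a proper
divisor of $\ell$, and let $\KC$ be built from $\UC(\g)$. There is an
isomorphism of $\OO$-algebras
\[ \dot u_\OO(\g)\longrightarrow K_0(\KC)_\OO \]
sending $(1-q^{2d_i})E_i1_\la$ to $[K_{E_i}\one_\la]$ and
$(1-q^{2d_i})F_i1_\la$ to $[K_{F_i}\one_\la]$. In $\KC$ we have
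$K_{E_i}^{\ell_i}\cong0\cong K_{F_i}^{\ell_i}$.
\item[(ii)] Let $\ell$ be odd, and let $\KC$ be built from $\UC^\imath$ of
quasi-split type AIII. There is an isomorphism
$\dot u^\imath_\OO\to K_0(\KC)_\OO$ sending $(1-q^2)b_j1_\la$ to
$[K_j\one_\la]$.
\end{itemize}
In both cases every $1$-morphism of $\KC$ has both adjoints.
\end{cor}

\begin{proof}
Combine Theorem \ref{thm-main} with Examples \ref{eg-U} and \ref{eg-iU} and
Propositions \ref{prop-potential} and \ref{prop-adjoint}. Only the vanishing
remains. The algebra $R(\ell_i\alpha_i)$ acts on $\mathcal E_i^{\ell_i}$, and
$K_{E_i}^{\ell_i}$ is the image of its Koszul word under the resulting additive
functor. This Koszul word is contractible by Proposition \ref{prop-generation}.
The same applies to $\mathcal F_i$.
\end{proof}

\begin{rmk}
The base change to $\OO$ cannot be omitted. Indeed $\chi$ is defined over
$\Z[q]/(q^{2\ell}-1)$, where $\Phi_\ell(q^2)$ does not kill $[\one_\la]$. It is
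not the base change that makes the answer small, however. With the potential
$W=0$, the image of $\chi$ would be the whole divided power form.
\end{rmk}

\subsection{Cyclotomic quotients and simple modules}

Let $\UC=\UC(\g)$, and let $\mu$ be a dominant weight. The cyclotomic quotient
$\VC^\mu=\bigoplus_\la\VC^\mu_\la$ is a $2$-representation of $\UC$ with finite
dimensional graded morphism spaces \cite{KK,We1}. Its highest weight category
consists of the sums of shifts of one object $v$, which satisfies
$\END(v)=\Bbbk$ and $\mathcal E_iv=0$.

The bubble $W_\la$ is central in $\VC^\mu_\la$, and $\KC$ acts on
$\bigoplus_\la\HMF(\VC^\mu_\la)$. No extra structure on the $2$-representation
is needed for this. Since $W_\mu$ kills $v$, the object $v$ is a factorization.
Let $\LC^\mu$ be the triangulated subcategory generated by the objects $Xv$, for
$X\in\KC_\mu$. It is stable under $\KC$.

For $M,N\in\LC^\mu$, the complex $\HOM(M,N)$ is a finite factorization of $0$
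over $\Bbbk$. Hence
\[ \langle M,N\rangle:=\chi(\HOM(M,N))\in\OO \]
defines a sesquilinear form on $K_0(\LC^\mu)_\OO$. Choose $\zeta\in\mathbb C$
whose square has order $\ell$, and extend scalars to $\FF=\mathbb Q(\zeta)$ by
$q\mapsto\zeta$. The \emph{numerical Grothendieck group} of $\LC^\mu$ is the
quotient of $K_0(\LC^\mu)_\FF$ by the right radical of this form.

\begin{thm}\label{thm-simple}
The numerical Grothendieck group of $\LC^\mu$ is the simple
$\dot u_\FF(\g)$-module of highest weight $\mu$.
\end{thm}

\begin{proof}
By Corollary \ref{cor-main}, $V:=K_0(\LC^\mu)_\FF$ is a module over
$\dot u_\FF(\g)$, generated by the highest weight vector $[v]$. Its $\mu$-weight
space is $\FF[v]$, and $\langle v,v\rangle=1$. So $V$ has a unique maximal
proper submodule. It consists of the $m$ such that $\langle v,am\rangle=0$ for
all $a\in\dot u_\FF(\g)$.

By adjunction, $\langle Xv,m\rangle=\langle v,[X^\vee]m\rangle$. The classes
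$[Xv]$ span $V$. Every $1$-morphism is a right adjoint by Proposition
\ref{prop-adjoint}, so the classes $[X^\vee]$ span $1_\mu\dot u_\FF(\g)$. The
right radical is therefore the maximal proper submodule.
\end{proof}

\begin{thebibliography}{BWW}

\bibitem[BS]{BS} H. Bao and T. Sale, Quantum symmetric pairs at roots of $1$,
arXiv:1910.04393.

\bibitem[Br]{Br} J. Brundan, Graded triangular bases, arXiv:2305.05122.

\bibitem[BKM]{BKM} J. Brundan, A. Kleshchev and P. J. McNamara, Homological
properties of finite type Khovanov--Lauda--Rouquier algebras, \emph{Duke Math.
J.} 163 (2014), arXiv:1210.6900.

\bibitem[BWW]{BWW} J. Brundan, W. Wang and B. Webster, Categorification of
quasi-split iquantum groups, arXiv:2505.22929.

\bibitem[CM]{CM} N. Carqueville and D. Murfet, Adjunctions and defects in
Landau--Ginzburg models, \emph{Adv. Math.} 289 (2016).

\bibitem[CLS]{CLS} S. Cautis, A. D. Lauda and J. Sussan, Curved Rickard
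complexes and link homologies, arXiv:1901.08195.

\bibitem[CGR]{CGR} S. Chun, S. Gukov and D. Roggenkamp, Junctions of surface
operators and categorification of quantum groups, arXiv:1507.06318.

\bibitem[CF]{CF} L. Crane and I. B. Frenkel, Four-dimensional topological
quantum field theory, Hopf categories, and the canonical bases, \emph{J. Math.
Phys.} 35 (1994).

\bibitem[Dy]{Dy} T. Dyckerhoff, Compact generators in categories of matrix
factorizations, \emph{Duke Math. J.} 159 (2011).

\bibitem[EQ1]{EQ1} B. Elias and Y. Qi, An approach to categorification of some
small quantum groups II, arXiv:1302.5478.

\bibitem[EQ2]{EQ2} B. Elias and Y. Qi, A categorification of quantum
$\mathfrak{sl}(2)$ at prime roots of unity, arXiv:1503.05114.

\bibitem[KK]{KK} S.-J. Kang and M. Kashiwara, Categorification of highest weight
modules via Khovanov--Lauda--Rouquier algebras, \emph{Invent. Math.} 190 (2012).

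\bibitem[Ka]{Ka} S. Kato, Poincar\'e--Birkhoff--Witt bases and
Khovanov--Lauda--Rouquier algebras, \emph{Duke Math. J.} 163 (2014).

\bibitem[Kh]{Kh} M. Khovanov, Hopfological algebra and categorification at a
root of unity: the first steps, \emph{J. Knot Theory Ramifications} 25 (2016).

\bibitem[KL]{KL} M. Khovanov and A. D. Lauda, A categorification of quantum
$\mathfrak{sl}(n)$, \emph{Quantum Topol.} 1 (2010).

\bibitem[KQ]{KQ} M. Khovanov and Y. Qi, An approach to categorification of some
small quantum groups, \emph{Quantum Topol.} 6 (2015), arXiv:1208.0616.

\bibitem[KR]{KR} M. Khovanov and L. Rozansky, Matrix factorizations and link
homology, \emph{Fund. Math.} 199 (2008).

\bibitem[Kl]{Kl} A. Kleshchev, Affine highest weight categories and affine
quasihereditary algebras, \emph{Proc. London Math. Soc.} 110 (2015).

\bibitem[La]{La} A. D. Lauda, A categorification of quantum $\mathfrak{sl}(2)$,
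\emph{Adv. Math.} 225 (2010).

\bibitem[LQ]{LQ} R. Laugwitz and Y. Qi, A categorification of cyclotomic rings,
arXiv:1804.01478.

\bibitem[Lu]{Lu} G. Lusztig, \emph{Introduction to quantum groups},
Birkh\"auser, 1993.

\bibitem[Mc]{Mc} P. J. McNamara, Finite dimensional representations of
Khovanov--Lauda--Rouquier algebras I: finite type, \emph{J. Reine Angew. Math.}
707 (2015).

\bibitem[Po]{Po} L. Positselski, Two kinds of derived categories, Koszul
duality, and comodule-contramodule correspondence, \emph{Mem. Amer. Math. Soc.}
212 (2011).

\bibitem[Qi]{Qi} Y. Qi, Stable cellularity in hopfological algebra,
arXiv:2609.28295.

\bibitem[Ro]{Ro} R. Rouquier, $2$-Kac--Moody algebras, arXiv:0812.5023.

\bibitem[Se]{Se} G. Segal, Equivariant $K$-theory, \emph{Publ. Math. IH\'ES} 34
(1968).

\bibitem[St]{St} A. Stephens, \emph{A categorification of quantum
$\mathfrak{sl}(3)$ at a prime root of unity}, Ph.D. thesis, University of
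Oregon.

\bibitem[We1]{We1} B. Webster, Knot invariants and higher representation theory,
\emph{Mem. Amer. Math. Soc.} 250 (2017).

\bibitem[We2]{We2} B. Webster, Unfurling Khovanov--Lauda--Rouquier algebras,
arXiv:1603.06311.

\end{thebibliography}

\end{document}
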